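# Calderón–Zygmund estimates for the porous medium and fast diffusion equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For weak solutions of $\partial_tu-\Delta u^m=\operatorname{div}F$, the implication $F\in L^q\Rightarrow\nabla u^m\in L^q_{\rm loc}$ was known for $q$ slightly larger than $2$. We prove it for $q\le 4$, for every $m>1/2$ in the standard range, in every dimension, and for solutions of either sign. In every dimension $n\ge2$, the exponent $4$ is the largest that works for all $m>1$. We obtain every $q<\infty$ if $n=1$, and also for nonnegative solutions in explicit ranges of $m$. These include $(n-2)_+/n<m<1$ and the case $m=2$, $n\le3$.

## 1. Introduction

Write $u^m=|u|^{m-1}u$ and consider
$$\partial_tu-\Delta u^m=\operatorname{div}F,\qquad m>\frac{(n-2)_+}{n+2}.\tag{1.1}$$
This restriction on $m$ is assumed throughout. The Calderón–Zygmund problem asks for which $q>2$ the condition $F\in L^q$ implies $\nabla u^m\in L^q_{\rm loc}$. For the parabolic $p$-Laplacian it was solved by Acerbi and Mingione [AM]. For (1.1) there are two further obstacles: the natural geometry depends on both $u$ and its gradient, and $\nabla u^m$ can be unbounded even if $F=0$.

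### Previous results

* Gianazza and Schwarzacher [GS] proved Gehring-type higher integrability for nonnegative solutions. For signed solutions and systems, the implication holds for $q<2+\varepsilon$ with an unspecified small $\varepsilon$. This is due to Bögelein, Duzaar, Korte and Scheven [BDKS] for $m\ge1$, and to Bögelein, Duzaar and Scheven [BDS] for $m<1$. Later extensions, up to the recent [Sub], are of the same type. To my knowledge no larger range of $q$ was known.
* For nonnegative solutions *without* divergence data, more is known. The pressure gradient satisfies an $L^4$ estimate, sharp as $m\to\infty$ (Mellet–Perthame–Quirós [MPQ], David–Perthame [DP]). Pointwise gradient bounds hold for $\frac{n-1}{n+3}<m<1$ (Xu [Xu]) and in Bénilan's range $1<m<1+(n-1)^{-1/2}$. Sun and Yang [SY] survey such bounds, and estimate the gradient of a sufficiently high power of $u$ for every $m$.

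### Setting

Put
$$p=1/m,\qquad \beta(s)=|s|^{p-1}s,\qquad v=u^m,\qquad P=\max\{2,p+1\}.$$
Let $\kappa=p+1$ if $p\le1$, and $\kappa=2-n\frac{p-1}{p+1}$ if $p\ge1$. The restriction on $m$ says exactly that $\kappa>0$, or equivalently that $P$ is below the Sobolev exponent $2^*$.

A *box* is a product of an axis-parallel cube in $\mathbb R^n$ and a time interval, of unrelated sizes. Let $K_\rho=(-\rho,\rho)^n$ and $Q_\rho=K_\rho\times(-\rho,\rho)$. The mean value over $R$ is written $\langle\cdot\rangle_R$.

We treat the more general problem
$$\partial_t\beta(v)=\operatorname{div}J,\qquad |J-A\nabla v|\le\delta|\nabla v|+f\quad\text{in }Q_2.\tag{1.2}$$
Here $v\in L^P$, $\nabla v,J\in L^2$, $0\le f\in L^2$, and the equation holds in distributions. The matrix $A(x,t)$ is symmetric, with
$$\Lambda^{-1}I\le A\le\Lambda I,\qquad \big\langle|A-\langle A\rangle_R|\big\rangle_R\le\delta\quad\text{for every box }R\text{ in the domain}.\tag{1.3}$$
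Equation (1.1) is the case $A=I$, $f=|F|$.

We say that **CZ($q$)** holds if for every $\Lambda$ there are $\delta,C>0$, depending only on $n,m,q,\Lambda$, such that (1.2) and (1.3) imply
$$\iint_{Q_1}|\nabla v|^q\le C\iint_{Q_2}f^q+C\Big(1+\iint_{Q_2}\big(|v|^P+|\nabla v|^2+f^2\big)\Big)^{1+\frac{q-2}{\kappa}}.\tag{1.4}$$

### New results

**Theorem 1.**

(a) If $m>1/2$, there is $\varepsilon=\varepsilon(n,m)>0$ such that CZ($q$) holds for $2<q<4+\varepsilon$.

(b) Let $n\ge2$ and $q>4$. For all large $m$, equation (1.1) with $F=0$ has a bounded nonnegative solution with $\nabla u^m\notin L^q_{\rm loc}$.

(c) If $n=1$, CZ($q$) holds for all $m>0$ and all $2<q<\infty$.

(d) For nonnegative solutions, CZ($q$) holds for all $2<q<\infty$ in each of these cases:

* $n=2$ and $0<m\le3$;
* $n=3$ and $\frac13<m\le2$;
* $n\ge4$ and $\frac{n-1}{n+3}<m<1+\frac1{\sqrt{n-1}}$.

(e) For each $n$ and $2<q<\infty$, CZ($q$) holds when $|m-1|$ is small enough.

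Parts (a), (c) and (e) allow solutions that change sign. By (a) and (b), for $n\ge2$ *the estimate holds for all $m>1$ if and only if $q\le4$.*

The range of validity can also be characterized for each fixed $m$. Say that **H($s$)** holds if there is $C$ such that every solution of
$$\partial_t\beta(v)=\Delta v\tag{1.5}$$
in $Q_2$ with $|v|\le1$ satisfies $\|\nabla v\|_{L^s(Q_1)}\le C$. Let $q_*=q_*(n,m)$ be the supremum of such $s$.

**Theorem 2.** For $2<q<\infty$,
$$\mathrm{CZ}(q)\iff \mathrm H(q)\iff q<q_*.$$
The same holds if all three notions are restricted to nonnegative solutions.

**Corollary 3.** Assume CZ($q$). Let $u\in L^\infty(\mathbb R;L^{m+1}(\mathbb R^n))$ solve (1.1) in $\mathbb R^{n+1}$, with $\nabla u^m,F\in L^2$. Then
$$\|\nabla u^m\|_{L^q(\mathbb R^{n+1})}\le C(n,m,q)\,\|F\|_{L^q(\mathbb R^{n+1})}.$$

The corollary covers the Cauchy problem with zero initial data.

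I do not compute $q_*$ in general. For signed solutions with $m\le\frac12$ and $2\le n\le5$, I obtain only the criterion of Theorem 2.

### Method

We use the idea of Phan's treatment [Ph] of elliptic equations whose coefficients depend on $u$, which builds on [HNP]. It has two parts.

1. Normalizing a solution changes the equation, so one carries the scaling parameter along and proves estimates uniformly over the resulting family.
2. Only the equation seen at large gradients needs to be regular.

Here the parameter is the ratio of the size of $v$ to its oscillation, and the family is compactified by the heat equation. The second part gives the exponent $4$: at large gradients, a solution of (1.5) is close to a *harmonic* function unless it dissipates much energy.

As in [Ph], asymptotically linear fluxes are allowed. Suppose $J=\mathbf a(x,t,u,\nabla v)+F$, where $|\mathbf a(x,t,u,\xi)-A\xi|\le\omega(|\xi|)(1+|\xi|)$ with $\omega$ bounded and $\omega(\infty)=0$. Then (1.2) holds with $f=|F|+C_\delta$. If $A$ is continuous, (1.3) holds after localizing.

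The level-set argument follows Caffarelli–Peral [CP] and [AM], with the covering argument replaced by an adaptive dyadic partition. Theorem 2 is a nonlinear analogue of Shen's criterion [Sh].

## 2. Preliminaries

Constants $c,C$ depend on $n,m,\Lambda$ and on the exponents under discussion. We always take $\delta\le1/(2\Lambda)$. Besides the classical theory of uniformly parabolic equations [LSU], we use three standard facts.

**(F1)** Weak solutions of (1.5) are locally bounded and locally Hölder continuous. On compact subsets, the bounds depend on the solution only through an upper bound for its $L^P$ norm. See [DGV], applied to $u_\pm$, for boundedness, and [Li] for continuity.

**(F2)** The maximal operator $M$ over all boxes is bounded on $L^s$ for $s>1$, and boxes with diameter tending to $0$ differentiate $L^s$ functions [JMZ].

**(F3)** Let $\Phi\ge0$ be bounded on $[\rho_0,\rho_1]$, with $\Phi(\rho)\le\frac12\Phi(\rho')+X(\rho'-\rho)^{-\gamma}+Y$ whenever $\rho<\rho'$. Then $\Phi(\rho_0)\le C_\gamma\big(X(\rho_1-\rho_0)^{-\gamma}+Y\big)$ [Gi, Lemma 6.1].

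Equation (1.5) is invariant under $v\mapsto L^{-1}v(rx,r^2L^{p-1}t)$. By this scaling and a finite covering, H($s$) is equivalent to the same statement for any pair of boxes $R\Subset R'$ and any bound $|v|\le L$. By a linear change of variables, H($s$) and (F1) extend to constant symmetric elliptic matrices, with constants depending on the ellipticity.

### The family of equations

For $a\in\mathbb R$ define
$$\beta_a(w)=\frac{\beta(a+w)-\beta(a)}{(1+|a|)^{p-1}},\qquad \beta_{\pm\infty}(w)=pw,\qquad B_a(w)=\int_0^ws\,d\beta_a(s).$$
Each $\beta_a$ is strictly increasing. Both $\beta_a$ and $B_a$ depend continuously on $a\in[-\infty,\infty]$, locally uniformly in $w$.

From $|\beta(b)-\beta(b')|\simeq|b-b'|(|b|+|b'|)^{p-1}$ we get
$$|\beta_a(w)|\simeq|w|\Big(\frac{|a|+|w|}{1+|a|}\Big)^{p-1},\qquad B_a(w)\simeq w\beta_a(w).\tag{2.1}$$
For the lower bound on $B_a$, integrate only from $w/2$ to $w$. Hence, uniformly in $a$,
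$$c|w|^{\min\{1,p\}}\le|\beta_a(w)|\le C|w|^{P-1}\quad\text{for }|w|\ge1,\tag{2.2}$$
$$|w|+|\beta_a(w)|\le C(1+B_a(w)),\qquad B_a(w)\le C(1+|w|)^P.\tag{2.3}$$

For any probability measure $\nu$ and $b\in\mathbb R$,
$$\Big|\beta^{-1}\Big(\int\beta(\phi)\,d\nu\Big)-b\Big|\le C\|\phi-b\|_{L^P(\nu)}.\tag{2.4}$$
Indeed, by homogeneity we may assume the norm is $1$. The left side equals $|\beta_b^{-1}(\int\beta_b(\phi-b)\,d\nu)|$, which is bounded by (2.2).

Suppose $\partial_t\beta_a(w)=\theta\operatorname{div}J$, with $w\in L^P$ and $\nabla w,J\in L^2$. Then
$$\iint B_a(w)\,\partial_t\phi=\theta\iint J\cdot\nabla(w\phi)\qquad\text{for }\phi\in C_c^\infty.\tag{2.5}$$
To see this, write $[g]_\tau=g(\cdot,t+\tau)-g(\cdot,t)$. Monotonicity gives
$$w(t)\,[\beta_a(w)]_\tau\le[B_a(w)]_\tau\le w(t+\tau)\,[\beta_a(w)]_\tau.$$
Multiply by $\phi/\tau$ with $\phi\ge0$, insert $[\beta_a(w)]_\tau=\theta\operatorname{div}\int_t^{t+\tau}J$, and let $\tau\to0$. Both bounds have the same limit, which proves (2.5).

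## 3. Estimates that are uniform in the parameter

Since $2\le P<2^*$, we can fix $\ell>P$ and $\sigma\in(1,2)$ with
$$W^{1,\sigma}(K_4)\subset L^\ell(K_4),\qquad \sigma(1-1/\ell)>1.$$
Fix $0\le\eta\in C_c^\infty(K_1)$ with integral $1$. For a cube $K$, let $\eta_K$ be its translated and dilated copy on $K$, again with integral $1$.

A *normalized solution*, with parameters $a\in\mathbb R$ and $\theta\in(0,1]$, is a solution of $\partial_t\beta_a(w)=\theta\operatorname{div}J$ in $Q_4$ such that $|J-A\nabla w|\le\delta|\nabla w|+f$, condition (1.3) holds, and
$$\langle|\nabla w|^\sigma\rangle_{Q_4}\le1,\qquad\langle f^2\rangle_{Q_4}\le1,\qquad\iint_{Q_1}\beta_a(w)\,\eta=0.$$

**Lemma 3.1.** Let $w$ be a normalized solution.

(i) For each of the $2^n$ dyadic children $K'$ of $K_1$ and a.e. $t$, we have $|\int\beta_a(w(t))\eta_{K'}|\le C$. The constant is independent of $a$ and $\theta$.

(ii) There is $\varepsilon_0>0$ such that, if $\theta\ge\theta_0>0$, then
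$$\iint_{Q_3}\Big(|\nabla w|^2+\big(1+w^2+B_a(w)\big)^{1+\varepsilon_0}\Big)\le C(\theta_0).$$

*Proof.* (i) We have $\|J\|_{L^1}\le C$. Hence $t\mapsto\int\beta_a(w)\eta_K$ has oscillation at most $C$ on $(-4,4)$, both for $K=K_1$ and for $K=K'$. By the normalization and (2.2), the function $b(t)=\beta_a^{-1}(\int\beta_a(w(t))\eta)$ is bounded by $C$.

Let $\bar w(t)$ be the mean of $w(t)$ over $K_4$. Applying (2.4) to $a+w$ gives $|b(t)-\bar w(t)|\le C\|w(t)-\bar w(t)\|_{L^P(K_4)}$. By the Sobolev–Poincaré inequality,
$$\|w(t)\|_{L^\ell(K_4)}\le C\big(1+\|\nabla w(t)\|_{L^\sigma(K_4)}\big).\tag{3.1}$$
The right side is at most $C$ on a set of times of positive measure. At those times $\int_{K_4}|\beta_a(w)|\le C$. The oscillation bound now gives (i).

(ii) Put $\vartheta=1-\sigma/\ell$ and $S(\rho)=1+\operatorname{ess\,sup}_{|t|<\rho}\int_{K_\rho}B_a(w)$. Since $\vartheta+\sigma/P>1$ and $\vartheta+\sigma>2$, (2.3) gives, for some $\varepsilon_0>0$,
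$$(1+w^2+B_a(w))^{1+\varepsilon_0}\le C(1+B_a(w))^\vartheta(1+|w|)^\sigma.$$
Hölder's inequality in $x$ and (3.1) yield
$$\iint_{Q_\rho}(1+w^2+B_a(w))^{1+\varepsilon_0}\le CS(\rho)^\vartheta.\tag{3.2}$$
Using the usual cutoffs in (2.5), we obtain for $3\le\rho<\rho'\le4$
$$S(\rho)+\iint_{Q_\rho}|\nabla w|^2\le\frac C{(\rho'-\rho)^2}\iint_{Q_{\rho'}}(1+w^2+B_a(w)).$$
In particular $S(7/2)<\infty$. For $\rho'\le7/2$, (3.2) and Young's inequality bound the right side by $\frac12S(\rho')+C(\rho'-\rho)^{-C}$. Apply (F3), and then (3.2). ∎

From now on $\theta_0=\theta_0(n,m,\Lambda)$ is the constant of Proposition 4.1 below, whose proof uses only part (i).

A *model solution* is a solution of
$$\partial_t\beta_a(w)=\theta\operatorname{div}(A_0\nabla w)\quad\text{in }Q_3$$
that satisfies the bound in Lemma 3.1(ii). Here $a\in[-\infty,\infty]$, $\theta\in[\theta_0,1]$, and $A_0$ is constant and symmetric with $\Lambda^{-1}I\le A_0\le\Lambda I$.

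**Lemma 3.2.** Let $w_j$ be normalized solutions with $\theta_j\ge\theta_0$, $\delta_j\to0$ and $f_j\to0$ in $L^2$. Along a subsequence, $a_j\to a\in[-\infty,\infty]$ and $w_j$ converges a.e. in $Q_3$ to a model solution $w$ with parameter $a$. Moreover $\nabla w_j\to\nabla w$ strongly in $L^2(Q_1)$.

*Proof.* Pass to a subsequence with $a_j\to a$, $\theta_j\to\theta$, and $A_j\to A_0$ a.e., where $A_0$ is constant. We first argue as in [AL]. For $0\le\zeta\in C_c^\infty(K_3)$, Lemma 3.1(ii) gives
$$\int_{-3}^{3-\tau}\!\!\int\zeta\,[\beta_{a_j}(w_j)]_\tau[w_j]_\tau=-\theta_j\int_{-3}^{3-\tau}\!\!\int\Big(\int_t^{t+\tau}J_j\Big)\cdot\nabla(\zeta[w_j]_\tau)\le C_\zeta\tau.$$
The family $\{\beta_a\}$ is compact. So $(\beta_a(b)-\beta_a(b'))(b-b')$ has a positive lower bound, independent of $a$, when $b,b'$ are bounded and $|b-b'|$ is bounded below.

Since $w_j$ is bounded in $L^2$, it follows that $[w_j]_\tau\to0$ as $\tau\to0$, uniformly in $j$, locally in measure and hence in $L^1_{\rm loc}$. Spatial translations are controlled by $\nabla w_j$. By the Kolmogorov–Riesz theorem, a subsequence converges a.e. to some $w$.

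By Lemma 3.1(ii) and (2.3), we have on $Q_3$:

* $w_j\to w$ in $L^2$;
* $\beta_{a_j}(w_j)\to\beta_a(w)$ and $B_{a_j}(w_j)\to B_a(w)$ in $L^1$;
* $\nabla w_j\rightharpoonup\nabla w$ and $J_j\rightharpoonup A_0\nabla w$ weakly in $L^2$.

Thus $w$ is a model solution. It belongs to $L^P$ by (2.1) if $a$ is finite, and it is smooth otherwise.

Now compare (2.5) for $w_j$ and for $w$, using $\|J_j-A_j\nabla w_j\|_{L^2(Q_3)}\to0$. For $0\le\phi\in C_c^\infty(Q_3)$ this gives
$$\iint\phi\,A_j\nabla w_j\cdot\nabla w_j\to\iint\phi\,A_0\nabla w\cdot\nabla w.$$
Since $A_j\nabla w\to A_0\nabla w$ strongly in $L^2$, we conclude that $\iint\phi\,A_j\nabla(w_j-w)\cdot\nabla(w_j-w)\to0$. ∎

**Lemma 3.3.** If H($s$) holds, then every model solution satisfies $\langle|\nabla w|^s\rangle_{Q_1}\le C_1$, with $C_1$ independent of $a$.

*Proof.* For $a=\pm\infty$ the equation is linear with constant coefficients, and the claim is classical.

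For finite $a$, the function $V=(a+w)/(1+|a|)$ solves $\partial_t\beta(V)=\theta\operatorname{div}(A_0\nabla V)$. Its $L^P(Q_3)$ norm is bounded uniformly. This is clear for $p\le1$. For $p>1$ it follows from (2.1), which gives $|w|^{p+1}\le C(1+|a|)^{p-1}B_a(w)$. By (F1), $V$ has uniformly bounded Hölder norm on $Q_2$.

Also $\|V-\frac a{1+|a|}\|_{L^2(Q_3)}\le C/(1+|a|)$. Hence there is $a_0$ such that $\frac12\le|V|\le2$ on $Q_2$ whenever $|a|\ge a_0$. In that case $w$ is a classical solution of
$$p|V|^{p-1}\partial_tw=\theta\operatorname{div}(A_0\nabla w).$$
Linear Schauder estimates give $\|\nabla w\|_{L^\infty(Q_1)}\le C\|w\|_{L^2(Q_2)}\le C$.

If $|a|\le a_0$, apply H($s$) to $V$. ∎

## 4. An adaptive Calderón–Zygmund decomposition

Let $v$ satisfy (1.2) and (1.3). Let $h\ge f$ be any function in $L^2(Q_2)$, extended by zero, and put
$$E=1+\iint_{Q_2}(|v|^P+|\nabla v|^2+h^2).$$

Fix a level $\lambda\ge1$. Let $R=K\times I$ be a box with centre $(x_0,t_0)$, spatial half-side $r$ and temporal half-length $\tau$. Define
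$$\mu(R)=\beta^{-1}\Big(\frac1{|I|}\iint_R\beta(v)\,\eta_K\Big),\qquad d(R)=|\mu(R)|+\lambda r,\qquad\theta(R)=\frac{\tau}{r^2d(R)^{p-1}}.$$
Let $4R$ be the concentric box with all sides multiplied by $4$. Call $R$ *good* if $4R\subset Q_2$ and
$$\langle|\nabla v|^\sigma\rangle_{4R}\le\lambda^\sigma,\qquad\langle h^2\rangle_{4R}\le\lambda^2.$$
If $R$ is good and $\theta(R)\le1$, direct substitution shows that
$$w_R(x,t)=\frac{v(x_0+rx,t_0+\tau t)-\mu(R)}{\lambda r}$$
is a normalized solution. Its parameters are $a=\mu(R)/(\lambda r)$ and $\theta=\theta(R)$, and its data are the rescaled versions of $J/\lambda$ and $f/\lambda$.

**Proposition 4.1.** There are $\theta_0,c,C>0$, depending only on $n,m,\Lambda$, with the following property. Let $1\le\rho<\rho'\le2$ and
$$\lambda\ge\lambda_0:=C(\rho'-\rho)^{-C}E^{1/\kappa}.$$
Then there is a countable family $\mathcal F$ of disjoint good boxes, each with $\theta_0\le\theta(R)\le1$, such that $|\nabla v|\le\lambda$ a.e. in $Q_\rho\setminus\bigcup\mathcal F$ and
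$$\sum_{R\in\mathcal F}|R|\le\frac C{\lambda^2}\iint_{Q_{\rho'}\cap\{|\nabla v|>c\lambda\}}|\nabla v|^2+\big|\{M(h^2)>c\lambda^2\}\big|.\tag{4.1}$$

*Proof. Step 1: roots.* Let $e=(\rho'-\rho)/8$. Tile $\mathbb R^{n+1}$ by boxes with
$$r=e\lambda^{2/P-1},\qquad\tau=\tfrac12r^{p+1}\lambda^{p-1}.$$
The *roots* are the tiles that meet $Q_\rho$. Since $r,\tau\le e$, they satisfy $4R\subset Q_{\rho'}$. We have
$$|R|=c\,e^{n+p+1}\lambda^{\kappa-2},\qquad(\lambda r)^P=e^P\lambda^2,\qquad|\mu(R)|^P\le CE/|R|,$$
the last by Jensen's inequality. So for $\lambda\ge\lambda_0$ every root is good and has $|\mu(R)|\le\lambda r$. It follows that $c\le\theta(R)\le1$.

*Step 2: children.* Let $R=K\times I$ be good, with $\theta(R)\le1$. For each dyadic child $K'$ of $K$ and each interval $I'\subset I$, Lemma 3.1(i) and (2.2) give
$$|\mu(K'\times I')-\mu(R)|\le C\lambda r.\tag{4.2}$$
Consequently $d(K'\times I')\simeq d(R)$, and
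$$\theta(K'\times I')\simeq\theta(R)\,|I'|/|I|.\tag{4.3}$$

The *children* of $R$ are the boxes $K'\times I'$ in which $I'$ is a maximal dyadic subinterval of $I$ with $\theta(K'\times I')\le1$. We allow $I'=I$. By (4.3), the children partition $R$ up to a null set. Each child $R'$ has $|R'|\ge c|R|$ and $4R'\subset4R$. If $I'\ne I$, maximality and (4.3) give $\theta(R')\ge c$.

Starting from the roots, proceed as follows. If all children of a box are good, replace the box by its children and continue. Otherwise put the box into $\mathcal F$ and stop there. The boxes in $\mathcal F$ are good and disjoint.

*Step 3: lower bound for $\theta$.* Any box produced is the last member of a chain $R_0\supset\dots\supset R_k$ of successive generations with the same time interval, where $R_0$ is a root or arose from a proper subdivision in time. Thus $\theta(R_0)\ge c$.

Let $r_0$ be the half-side of $R_0$. Summing (4.2) gives $|\mu(R_k)-\mu(R_0)|\le C\lambda r_0$. Hence
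$$c2^{-k}d(R_0)\le d(R_k)\le Cd(R_0).$$
Therefore
$$\theta(R_k)=4^k\Big(\frac{d(R_0)}{d(R_k)}\Big)^{p-1}\theta(R_0)\ge c\,2^{k\min\{2,p+1\}}\ge c=:\theta_0.$$

*Step 4: the complement of $\mathcal F$.* Almost every point of $Q_\rho\setminus\bigcup\mathcal F$ lies in an infinite chain of good boxes $R_k$. Along it $r_k\to0$. By (4.2), $\lambda r_k\le d(R_k)\le Cd(R_0)$, so $\tau_k\le r_k^2d(R_k)^{p-1}\to0$. Since $|\nabla v|^\sigma\in L^{2/\sigma}$, (F2) gives $|\nabla v|\le\lambda$ at almost every such point.

*Step 5: the measure of $\mathcal F$.* Each $R\in\mathcal F$ has a child of comparable measure that is not good. So $\langle|\nabla v|^\sigma\rangle_{4R}>c\lambda^\sigma$ or $\langle h^2\rangle_{4R}>c\lambda^2$. Hence
$$\bigcup\mathcal F\subset\{M(|\nabla v|^\sigma\mathbf 1_{Q_{\rho'}})>c\lambda^\sigma\}\cup\{M(h^2)>c\lambda^2\}.$$
In the first set, discard the part of $|\nabla v|^\sigma$ below $c\lambda^\sigma/2$ and use the boundedness of $M$ on $L^{2/\sigma}$. This gives (4.1). ∎

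**Lemma 4.2.** There is $C_0=C_0(n,m,\Lambda,q)$, locally bounded in $q\in(2,\infty)$, with the following property. Let $2\le s<q$, $\nabla v\in L^s(Q_2)$, $h\in L^q$ and $L\ge1$. Suppose that every box supplied by Proposition 4.1, for all $\rho,\rho',\lambda$, satisfies
$$\big\langle|\nabla w_R|^s\mathbf 1_{\{|\nabla w_R|>L\}}\big\rangle_{Q_1}\le\varepsilon,\qquad\text{where}\quad C_0(q-s)L^{q-s}\varepsilon\le\tfrac12.\tag{4.4}$$
Then
$$\iint_{Q_1}|\nabla v|^q\le C\iint_{Q_2}h^q+CL^{q-s}E^{(q-s)/\kappa}\iint_{Q_2}|\nabla v|^s.$$

*Proof.* For $\lambda\ge\lambda_0$, Proposition 4.1 and (4.4) give
$$\iint_{Q_\rho\cap\{|\nabla v|>L\lambda\}}|\nabla v|^s\le\varepsilon\lambda^s\sum_{R\in\mathcal F}|R|.$$
For $\lambda<\lambda_0$, bound the left side by $\iint_{Q_2}|\nabla v|^s$. Multiply by $(q-s)L^{q-s}\lambda^{q-s-1}$ and integrate over $0<\lambda<\bar\lambda$. The left side becomes
$$\Phi(\rho)=\iint_{Q_\rho}|\nabla v|^s\min\{|\nabla v|,L\bar\lambda\}^{q-s}<\infty.$$

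On the right we use (4.1). Its first term contributes
$$\int_0^{\bar\lambda}\lambda^{q-3}\iint_{Q_{\rho'}\cap\{|\nabla v|>c\lambda\}}|\nabla v|^2\,d\lambda=\frac1{q-2}\iint_{Q_{\rho'}}|\nabla v|^2\min\Big\{\frac{|\nabla v|}c,\bar\lambda\Big\}^{q-2}\le C\Phi(\rho').$$
By (F2), its second term contributes $\int_0^\infty\lambda^{q-1}|\{M(h^2)>c\lambda^2\}|\,d\lambda\le C\iint h^q$. Altogether,
$$\Phi(\rho)\le C_0(q-s)L^{q-s}\varepsilon\Big(\Phi(\rho')+\iint h^q\Big)+(L\lambda_0)^{q-s}\iint_{Q_2}|\nabla v|^s.$$
Apply (F3) and let $\bar\lambda\to\infty$. ∎

## 5. Proofs of Theorem 2, Theorem 1(e) and Corollary 3

**If $q<q_*$, then CZ($q$) holds.** Choose $s>q$ such that H($s$) holds. We claim that for each $L\ge1$ there is $\delta>0$ such that every normalized solution with this $\delta$, with $\theta\ge\theta_0$ and with $\langle f^2\rangle_{Q_4}\le\delta^2$ satisfies
$$\big\langle|\nabla w|^2\mathbf 1_{\{|\nabla w|>L\}}\big\rangle_{Q_1}\le2C_1L^{2-s}.\tag{5.1}$$
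Otherwise Lemma 3.2 yields a model solution with $\langle|\nabla w|^2\mathbf 1_{\{|\nabla w|\ge L\}}\rangle_{Q_1}\ge2C_1L^{2-s}$. This contradicts Lemma 3.3.

Choose $L$ with $2C_0C_1(q-2)L^{q-s}\le\frac12$, and then choose $\delta$ by the claim. Lemma 4.2, with exponents $2<q$ and $h=f/\delta$, gives (1.4).

**CZ($q$) implies H($q$).** Let $|v|\le1$ solve (1.5) in $Q_3$. Then (2.5) bounds $\|\nabla v\|_{L^2(Q_2)}$, and (1.4) applies with $f=0$.

**H($q$) implies $q<q_*$.** Let $|v|\le1$ solve (1.5) in $Q_3$, and take $h=0$. Then $E$ and $\|\nabla v\|_{L^q(Q_2)}$ are bounded. Each $w_R$ is itself a model solution, so $\langle|\nabla w_R|^q\rangle_{Q_1}\le C_1$ by Lemma 3.3. Apply Lemma 4.2 with exponents $q<q'$, $L=1$ and $\varepsilon=C_1$. Condition (4.4) holds if $q'-q$ is small. Thus H($q'$) holds.

If $v\ge0$, then $a+w_R\ge0$. This persists in limits with finite $a$, so Lemma 3.3 uses H($s$) only for nonnegative solutions. Theorem 2 is proved. ∎

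**Proof of Theorem 1(e).** For $p$ near $1$ we can fix $\ell$ and $\sigma$. The constants in Lemma 3.1, Proposition 4.1 and Lemma 4.2 are then uniform in $p$.

The proof of Lemma 3.2 also applies when the exponents vary and $p_j\to1$. In that case $\beta_{a_j}$ tends locally uniformly to the identity, whatever the $a_j$ are. The limit therefore solves a linear equation with constant coefficients, and has a uniformly bounded gradient in $Q_1$.

So, with $s=q+1$ and a suitable $C_1$, (5.1) holds for each $L$ once $\delta$ and $|p-1|$ are small. Conclude as above. ∎

**Proof of Corollary 3.** For $r>1$ put $\lambda=r^{-1-n/(p+1)}$ and $T=r^{2-n(p-1)/(p+1)}$, so that $\lambda^2r^nT=1$. The functions $v(rx,Tt)/(\lambda r)$ and $F(rx,Tt)/\lambda$ satisfy the same equation.

This scaling preserves $\|v\|_{L^\infty_tL^{p+1}_x}$, $\|\nabla v\|_{L^2}$ and $\|F\|_{L^2}$. Hence the last term of (1.4) is bounded by a constant $C'$ independent of $r$; for $p<1$ we also use Poincaré's inequality. Scaling back,
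$$\iint_{K_r\times(-T,T)}|\nabla v|^q\le C\iint|F|^q+C'\lambda^{q-2}.$$
As $r\to\infty$, we have $T\to\infty$ and $\lambda\to0$. ∎

## 6. Signed solutions and the exponent 4

By Theorem 2, it remains to study solutions of (1.5) with $|v|\le1$. We may assume that they are defined on as large a fixed box as we need.

### 6.1. Smooth approximation

Let $\Omega\times(t_1,t_2)$ be a compactly contained cylinder that contains $Q_4$, with $\Omega$ a ball. Put
$$\beta^\epsilon(s)=p\int_0^s(y^2+\epsilon^2)^{(p-1)/2}dy,\qquad 0<\epsilon<1.$$
Let $v_\epsilon$ solve the uniformly parabolic equation $\partial_t\beta^\epsilon(v_\epsilon)=\Delta v_\epsilon$, with the parabolic boundary values of the continuous function $v$. It is smooth inside, continuous up to the boundary, and satisfies $|v_\epsilon|\le1$.

The function $W=\int_{t_1}^t(v_\epsilon-v)$ vanishes on $\partial\Omega$, and $\Delta W=\beta(v_\epsilon)-\beta(v)+o(1)$ uniformly as $\epsilon\to0$. Since $\iint\Delta W\,\partial_tW=-\frac12\int|\nabla W(t_2)|^2\le0$, we get
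$$\iint(\beta(v_\epsilon)-\beta(v))(v_\epsilon-v)\to0.$$
Thus $v_\epsilon\to v$ in $L^2$, and it suffices to prove bounds uniform in $\epsilon$.

If $v\ge0$, the same argument works with $\beta^\epsilon(s)=\beta(s+\epsilon)$. Then $v$ is the limit of the smooth solutions $v_\epsilon+\epsilon$ of (1.5), which take values in $(0,2]$.

### 6.2. Proof of Theorem 1(a)

Let $p<2$ and $\Gamma(s)=|s|^ps$. By Theorem 2, it suffices to prove H($4$).

*Step 1: $\|\partial_t\Gamma(v)\|_{L^2(Q_2)}\le C$.* Put $D=1/(\beta^\epsilon)'$. Since $p<2$, we have $\int_{-1}^1D\le C$. Define $\Phi$ and $\Psi$ by
$$\Phi''=1+D,\qquad \Psi'=\Phi'(\beta^\epsilon)',\qquad\Phi(0)=\Phi'(0)=\Psi(0)=0.$$
They are bounded on $[-1,1]$ uniformly in $\epsilon$, and
$$(1+D(v_\epsilon))|\nabla v_\epsilon|^2=\Delta\Phi(v_\epsilon)-\partial_t\Psi(v_\epsilon).$$
So the left side is bounded in $L^1(Q_3)$.

Multiply the equation by $\zeta^2\partial_tv_\epsilon$, where $\zeta\in C_c^\infty(Q_3)$ equals $1$ on $Q_2$. Integration by parts and Young's inequality give
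$$\iint\zeta^2(\beta^\epsilon)'(v_\epsilon)|\partial_tv_\epsilon|^2\le C\iint_{Q_3}(1+D(v_\epsilon))|\nabla v_\epsilon|^2\le C.$$
Since $(\Gamma')^2\le C(\beta^\epsilon)'$ on $[-1,1]$, the claim follows.

*Step 2: the limit equation is elliptic.* Apply Section 4 with $A=I$, $f=0$ and
$$h=\big(|\partial_t\Gamma(v)|/\gamma\big)^{1/2},$$
where $\gamma>0$ is to be chosen. By Step 1, $\iint h^4\le C\gamma^{-2}$.

Let $\Gamma_a$ be defined like $\beta_a$, with $p+1$ in place of $p$. For a box $R$ from Proposition 4.1, with $d=d(R)$,
$$\big\langle|\partial_t\Gamma_a(w_R)|\big\rangle_{Q_4}=\frac{\tau}{\lambda r\,d^{\,p}}\big\langle|\partial_t\Gamma(v)|\big\rangle_{4R}\le\gamma\,\theta(R)\frac{\lambda r}{d}\le\gamma.\tag{6.1}$$

Consider any sequence $w_j$ of such functions with $\gamma_j\to0$, and its limit $w$ from Lemma 3.2. By (6.1), along a subsequence, the oscillation in time of $\Gamma_{a_j}(w_j(x,\cdot))$ tends to $0$ for a.e. $x$. Hence $\Gamma_a(w)$ is independent of time, and so is $w$.

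The model equation now says that $w$ is harmonic. By Lemma 3.1(ii), $|\nabla w|\le C_2(n,m)$ in $Q_1$.

Set $L=C_2+1$. The gradients converge strongly, so for every $\varepsilon>0$ there is $\gamma=\gamma(n,m,\varepsilon)>0$ such that all the $w_R$ satisfy
$$\big\langle|\nabla w_R|^2\mathbf 1_{\{|\nabla w_R|>L\}}\big\rangle_{Q_1}\le\varepsilon.$$
Take $\varepsilon=1/(4C_0L^2)$. Lemma 4.2, with $s=2$ and $q=4$, gives $\iint_{Q_1}|\nabla v|^4\le C$. ∎

### 6.3. Proof of Theorem 1(b)

We use focusing solutions, which also explain the sharpness of the $L^4$ pressure estimate in [DP].

For $m>1$, Aronson and Graveleau [AG] constructed a nontrivial nonnegative solution of (1.5) that is continuous on $\mathbb R^2\times(-\infty,0]$ and vanishes on a shrinking disc. It satisfies
$$v(\rho x,\rho^\alpha t)=\rho^\gamma v(x,t)\quad(\rho>0),\qquad\gamma=\frac{(2-\alpha)m}{m-1},$$
for some $\alpha=\alpha(m)\in(1,2)$. Aronson, Gil and Vázquez [AGV] proved that $\alpha(m)\to2$ as $m\to\infty$.

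Let $I(\rho)$ be the integral of $|\nabla v|^q$ over $\{|x|<\rho,\ -\rho^\alpha<t<0\}$. Then $I(1)>0$ and
$$I(\rho)=\rho^{2+\alpha-q(1-\gamma)}I(1).$$
As $m\to\infty$, the exponent tends to $4-q<0$. Since $I$ is nondecreasing, $I\equiv\infty$ for large $m$.

Continue $v$ past $t=0$ in a disc by solving the Cauchy–Dirichlet problem with initial value $v(\cdot,0)$ and zero lateral data [Va, Chapter 5]. The result is a bounded nonnegative weak solution near the origin. For $n>2$, let it be independent of the remaining variables. ∎

### 6.4. Proof of Theorem 1(c)

We use Kruzhkov's doubling of variables. Write $v$ for $v_\epsilon$, so that $v_t=D(v)v_{xx}$. With $\nu=\max\{1-p,\frac12\}<1$ we have
$$D(b)+D(b')\ge c|b-b'|^\nu\qquad\text{for }b,b'\in[-1,1].$$
Let $\omega(r)=r-\frac14r^{2-\nu}$. On $(0,4]$ we have $\omega(r)\ge r/2$ and $\omega''(r)=-cr^{-\nu}$.

Fix $(x_0,t_0)\in Q_1$, and on $[-2,2]^3$ consider
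$$Z=v(x,t)-v(y,t)-L\omega(|x-y|)-3\big[(x-x_0)^2+(y-x_0)^2+(t-t_0)^2\big].$$
A positive maximum of $Z$ must be interior, with $r=|x-y|>0$ and $v(x,t)-v(y,t)\ge Lr/2$. For large $L$, both $v_{xx}(x,t)$ and $-v_{xx}(y,t)$ are there at most $L\omega''(r)+6\le-cLr^{-\nu}$. Thus
$$-18\le v_t(x,t)-v_t(y,t)\le-c(Lr)^\nu Lr^{-\nu}=-cL^{1+\nu}.$$
This is impossible for large $L=L(m)$. So $Z\le0$, which gives $|v_x(x_0,t_0)|\le L$. Hence H($s$) holds for all $s$, and Theorem 2 applies. ∎

## 7. Nonnegative solutions: proof of Theorem 1(d)

Let $n\ge2$. By Theorem 2 and Section 6.1, it suffices to bound $|\nabla v|$ in $Q_1$ for smooth solutions $0<v\le2$ of (1.5) in $Q_3$. We use an integral form of Bernstein's method. It recovers the known ranges quoted in the introduction, and goes beyond Bénilan's range for $n=2,3$.

Choose an even integer $k\ge4$ and numbers $\gamma>0$ and $\alpha\in(0,1]$. Put
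$$g=(1-p)(1+\gamma),\qquad b=1-\alpha\frac{n-2}{n-1},\qquad\nu=\frac{k(1-\alpha)}{2b}.$$

**Lemma 7.1.** Suppose that $\xi\in\mathbb R$ and $\chi=\gamma-\alpha g-\xi$ satisfy $\gamma(k-1)-\xi(k+1)=\nu\chi$. Suppose also that
$$b\nu^2<k-1,\qquad\chi^2<4b\xi(1-g),\qquad-k\le g\le2,\qquad(1+\gamma)\Big(1-\frac nk\Big)\ge1.\tag{7.1}$$
Then $|\nabla v|\le C$ in $Q_1$.

*Proof. Step 1: a differential identity.* Write $v=z^{1+\gamma}$ and $G=|\nabla z|^2/z$. Then $pz_t=z^g(\Delta z+\gamma G)$.

Where $\nabla z\ne0$, put $e=\nabla z/|\nabla z|$ and write $D^2z\,e=Ne+U$ with $U\perp e$. Let $T$ be the block of $D^2z$ on $e^\perp$, with trace $H$ and trace-free part $T^\circ$. Thus $\Delta z=H+N$. Put $W=z^g|\nabla z|^{k-2}$ and
$$X_0=W(\Delta z+\gamma G)\nabla z,\qquad X_1=W(\Delta z\,\nabla z-D^2z\,\nabla z),\qquad X_2=WG\nabla z.$$
Differentiation gives
$$\begin{aligned}
\operatorname{div}X_0-\tfrac pk\partial_t|\nabla z|^k&=W(H+N+\gamma G)\big(H+(k-1)N\big),\\
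\operatorname{div}X_1&=W\big(H^2-|T|^2+kHN-k|U|^2+gGH\big),\\
\operatorname{div}X_2&=WG\big(H+(k+1)N+(g-1)G\big).
\end{aligned}$$
All terms vanish where $\nabla z=0$. With $X=X_0-\alpha X_1-\xi X_2$, we obtain
$$\tfrac pk\partial_t|\nabla z|^k+W\big(\mathcal Q+\alpha|T^\circ|^2+\alpha k|U|^2\big)=\operatorname{div}X,\tag{7.2}$$
where
$$\begin{aligned}
\mathcal Q&=bH^2+k(1-\alpha)HN+(k-1)N^2+\chi GH+\nu\chi GN+\xi(1-g)G^2\\
&=b(H+\nu N)^2+\chi G(H+\nu N)+\xi(1-g)G^2+(k-1-b\nu^2)N^2.
\end{aligned}$$
By (7.1), $\mathcal Q$ is positive definite in $(H,N,G)$. So the bracket in (7.2) is at least $c(|D^2z|^2+G^2)$.

*Step 2: localization.* We have $|X|\le CW|\nabla z|(|D^2z|+G)$. Multiply (7.2) by $\zeta^{k+2}$, where $0\le\zeta\in C_c^\infty(Q_3)$ equals $1$ on $Q_2$. With $y=\zeta|\nabla z|$, this gives
$$\sup_t\int\zeta^{k+2}|\nabla z|^k+\iint z^{g-2}y^{k+2}\le C\iint(1+z^g)y^k.$$
By Young's inequality,
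$$z^gy^k\le\varepsilon z^{g-2}y^{k+2}+C_\varepsilon z^{g+k},\qquad y^k\le\varepsilon z^{g-2}y^{k+2}+C_\varepsilon z^{(2-g)k/2}.$$
The remainders are bounded because $-k\le g\le2$. Hence $\int_{K_2}|\nabla z(t)|^k\le C$ for $|t|<2$. By Morrey's inequality and the last condition in (7.1),
$$|z(x,t)-z(x',t)|\le C|x-x'|^{1/(1+\gamma)}\quad\text{in }Q_2.\tag{7.3}$$

*Step 3: the gradient bound.* Fix $(x_0,t_0)\in Q_1$. Put $\mu=v(x_0,t_0)$ and $r=\varepsilon_1\mu$, where $\varepsilon_1$ is a small constant. The function
$$V(x,t)=\mu^{-1}v(x_0+rx,\,t_0+r^2\mu^{p-1}t)$$
solves (1.5) in $Q_1$, and $V(0,0)=1$. By (7.3), $V^{1/(1+\gamma)}$ oscillates by at most $1/10$ on $K_1$ at each time.

Let $j(t)=\int V^p\eta\,dx$ and $\bar z(t)=j(t)^{1/(p(1+\gamma))}$. Then $|V^{1/(1+\gamma)}-\bar z(t)|\le1/10$ on $K_1$. In particular $|\bar z(0)-1|\le1/10$.

As long as $\bar z\le2$, we have $|j'|=|\int V\Delta\eta|\le C$. Hence $\frac12\le\bar z(t)\le2$ for $|t|\le c$, and so $C^{-1}\le V\le C$ on $K_1\times(-c,c)$. Uniformly parabolic estimates give $|\nabla V(0,0)|\le C$. Therefore $|\nabla v(x_0,t_0)|\le C\mu/r\le C$. ∎

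It remains to choose the parameters.

**The range $\frac{n-1}{n+3}<m<1+\frac1{\sqrt{n-1}}$, for any $n\ge2$.** Take $\alpha=1$, so that $\nu=0$, $b=\frac1{n-1}$ and $\xi=\gamma\frac{k-1}{k+1}$. Then (7.1) holds for large $k$ provided $(n-1)g^2<4\gamma(1-g)$. With $s=\gamma/(1+\gamma)\in(0,1)$, this condition reads
$$(n-1)(1-p)^2<4s(p-s).$$
For $p\le1$ take $s=p/2$; the condition becomes $(n-1)(m-1)^2<1$. For $p>1$ take $s$ close to $1$; it then suffices that $(n-1)(p-1)<4$, that is, $m>\frac{n-1}{n+3}$.

**The case $n=2$, $2\le m\le3$.** Take $k=12$, $\gamma=\frac15$ and $\alpha=\frac9{20}$. Then $(1+\gamma)(1-n/k)=1$, $b=1$, $\nu=3.3$, and $b\nu^2=10.89<11$. Also $0.6\le g\le0.8$ and
$$\xi=\frac{1.54+1.485g}{9.7}\in(0.25,\,0.282).$$
So $|\chi|=\xi+0.45g-0.2<0.442$, and $\chi^2<0.196<0.2<4b\xi(1-g)$.

**The case $n=3$, $\frac85\le m\le2$.** Take $k=12$, $\gamma=\frac13$ and $\alpha=\frac23$. Then $(1+\gamma)(1-n/k)=1$, $b=\frac23$, $\nu=3$, and $b\nu^2=6<11$. Also $\frac12\le g\le\frac23$ and
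$$\xi=\tfrac4{15}+\tfrac g5\in\big[\tfrac{11}{30},\tfrac25\big].$$
So $|\chi|\le\frac{23}{45}$, and $\chi^2<0.27<0.32<4b\xi(1-g)$. This interval overlaps the first range, because $\frac85<1+\frac1{\sqrt2}$.

**The case $n=2$, $0<m\le\frac15$.** We use the forward, backward and elliptic Harnack inequality, valid for $\frac{(n-2)_+}n<m<1$ [DGV, Chapter 6]. For $(x_0,t_0)\in Q_1$ and $\mu=v(x_0,t_0)$, it gives
$$C^{-1}\mu\le v\le C\mu\quad\text{on }\{|x-x_0|<c,\ |t-t_0|<c\mu^{p-1}\}.$$
After rescaling, the equation is uniformly parabolic there. Hence $|\nabla v(x_0,t_0)|\le C\mu\le C$.

These four cases cover Theorem 1(d). ∎
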